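# The Noether number of the symmetric group

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Noether number $\beta(G)$ is the least degree that suffices to generate the polynomial invariants of every representation of a finite group $G$. Noether proved $\beta(S_n)\le n!$, and the best bounds since have had the form $n!/c^n$. We prove that in characteristic zero $\log\beta(S_n)\sim\sqrt{n\log n}$, matching the lower bound given by cyclic subgroups. We also prove that the Noether number of any finite group is quasi-polynomially bounded by those of its abelian subgroups. Finally, in every non-modular characteristic, every finite group has a characteristic cyclic subgroup of index at most $(|G|/\beta(G))^{100}$. This solves a problem of Hegedűs, Maróti and Pyber.

## 1. Introduction

Let $G$ be a finite group and $K$ a field whose characteristic does not divide $|G|$. The *Noether number* $\beta(G)$ is the least $d$ such that $K[V]^G$ is generated in degrees at most $d$ for every finite-dimensional $KG$-module $V$. It depends on $K$ only through the characteristic.

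Write $m(G)$ for the largest order of an element of $G$. By Landau's theorem, $\log m(S_n)\sim\sqrt{n\log n}$.

### Previous results

Noether [No] proved $\beta(G)\le |G|$ in characteristic zero. Fleischmann [Fl] and Fogarty [Fo] extended this to all non-modular characteristics. Schmid [Sc] showed that $\beta(H)\le\beta(G)$ for $H\le G$, so that $\beta(G)\ge m(G)$. Cziszter and Domokos [CD] classified the groups with $\beta(G)\ge |G|/2$.

Hegedűs, Maróti and Pyber [HMP] proved $\beta(T)\le |T|^{39/40}$ for simple groups $T$ of Lie type and for sporadic groups. For symmetric groups they obtained $\beta(S_n)<n!/2^{n/10}$ for $n>10$. To my knowledge, the best bounds for $S_n$ have remained
$$e^{(1+o(1))\sqrt{n\log n}}\le\beta(S_n)\le n!/c^n,$$
with a constant $c>1$.

They also proved that $G$ has a characteristic cyclic subgroup of index at most $(|G|/\beta(G))^{10\log_2k}$, where $k\ge 2^{10}$ bounds the degrees of the alternating composition factors. Their paper asks the following questions.

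1. Is $\beta(A_n)\le |A_n|^{39/40}$ for all $n\ge5$? Does every finite group have a characteristic cyclic subgroup of index polynomial in $|G|/\beta(G)$?
2. Is $\beta(T)\le m(T)^2$ for every finite simple group $T$?
3. Is $\beta(G)\le\alpha(G)^{100}$, where $\alpha(G)=\max\{\beta(A):A\le G\text{ abelian}\}$?

### New results

**Theorem A.** *In characteristic zero,*
$$m(S_n)\le\beta(S_n)\le m(S_n)\exp\big(O(\sqrt{n\log\log n})\big).$$
*In particular, $\log\beta(S_n)\sim\log\beta(A_n)\sim\sqrt{n\log n}$.*

Thus $\beta(A_n)=m(A_n)^{1+o(1)}$. In characteristic zero this answers Question 2 for all sufficiently large alternating groups, with the optimal exponent.

**Theorem B.** *There is an absolute constant $C$ such that, in characteristic zero, every finite group satisfies*
$$\alpha(G)\le\beta(G)\le\exp\big(C(\log\alpha(G))^{18}\big).$$

**Theorem C.** *In every non-modular characteristic, $\beta(A_n)\le |A_n|^{7/8}$ for $n\ge18$, and every finite group $G$ has a characteristic cyclic subgroup of index at most $(|G|/\beta(G))^{100}$.*

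Theorem C, with the cases $n\le17$ from [HMP], settles Question 1. Theorem B is a quasi-polynomial form of Question 3. We do not prove the polynomial form, nor Question 2 for groups of Lie type. Apart from the bound for $A_n$ in Theorem C, the theorems depend on the classification of finite simple groups.

### Method

Noether's idea is that all invariants come from the orbit power sums $\sum_g(gz)^k$ of linear forms $z$. She reduces these to $k\le |G|$ by treating the summands as independent variables. We instead choose $z$ so that the summands from one subgroup dominate the others in absolute value. This reduces the problem to a smaller group, at a cost that does not involve the index (Proposition 4.1). Section 5 constructs suitable linear forms, and Sections 6 and 7 iterate the reduction.

Logarithms are natural. Implied constants are absolute, and from now on $c$ denotes a small positive absolute constant. A *section* is a quotient of a subgroup.

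The *Hilbert ideal* is the ideal of $K[V]$ generated by the invariants of positive degree. We use the standard fact that if it contains all forms of degree $d$, then $K[V]^G$ is generated in degrees at most $d$ [DK, §3.8].

## 2. Proof of Theorem C

The following lemma combines Benson's form of the Fleischmann–Fogarty argument [DK, §3.8] with the greedy covering used by van Emde Boas and Kruyswijk for abelian groups (see [AGP, Theorem 1.1]).

**Lemma 2.1.** *Suppose $V^*\neq0$ is spanned by vectors whose stabilizers have order at least $s\ge1$. Then $K[V]^G$ is generated in degrees at most $(|G|/s)(2+\log s)$.*

*Proof.* Put $t=|G|/s$ and $d=\lceil t\log s\rceil+\lfloor t\rfloor\le t(2+\log s)$. Let $v_1,\dots,v_d$ be such vectors, with stabilizers $H_i$.

Choose cosets $H_ig_i$ successively, each covering as many new elements of $G$ as possible. Each covers at least a fraction $1/t$ of the uncovered elements. After $\lceil t\log s\rceil$ steps at most $t$ elements remain, so the $d$ cosets cover $G$. Hence
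$$\sum_{g\in G}\prod_{i=1}^d\big(v_i-gg_i^{-1}v_i\big)=0 .$$
Expanding shows that $|G|v_1\cdots v_d$ lies in the Hilbert ideal. ∎

Let $n\ge18$. The characteristic does not divide $n!$, so every irreducible $KA_n$-module is a quotient of a restricted Specht module $S^\lambda$.

Let $R$ and $C$ be the row and column groups of a $\lambda$-tableau. The irreducible $S_n$-module $S^\lambda$ has a nonzero $R$-fixed vector and a nonzero $(C\cap A_n)$-fixed vector. The $S_n$-translates of either vector span it. At most $x^2$ cells $(i,j)$ satisfy $ij\le x$, so
$$|R||C|=\prod_{(i,j)\in\lambda}ij\ \ge\ \prod_{k=1}^n\sqrt k=\sqrt{n!}.$$
Lemma 2.1 therefore applies to $A_n$ with $s=\frac12(n!)^{1/4}>4000$. Since $2+\log s\le\frac12\sqrt s$, we get $|A_n|/\beta(A_n)\ge2\sqrt s\ge|A_n|^{1/8}$.

The bound $|T|/\beta(T)\ge|T|^{1/40}$ is proved in [HMP] for all other nonabelian simple groups $T$, including $A_5,\dots,A_{17}$. If $H$ is almost simple with socle $T$, then $\beta(H)\le[H:T]\beta(T)$ and $|H|\le|T|^2$. Hence
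$$|H|/\beta(H)\ge|T|^{1/40}\ge(2|H|)^{1/100}.$$

The reduction theorem of [HMP, §5] states the following. Let $0<\varepsilon\le0.1$, and suppose $\beta(H)\le2^{-\varepsilon}|H|^{1-\varepsilon}$ for the almost simple groups $H$ whose socles are composition factors of $G$. Then $\beta(G)\le|Z|^\varepsilon|G|^{1-\varepsilon}$, where $Z$ is a characteristic cyclic subgroup of $G$ of maximal order.

Taking $\varepsilon=1/100$ proves Theorem C. ∎

## 3. A quantitative Noether number

From now on $K=\mathbb C$. For $U\subseteq[n]$, $g\in G$ and $x\in G^n$, let $g_Ux$ be obtained by multiplying the coordinates of $x$ in $U$ on the left by $g$. For $F:G^n\to\mathbb C$ put
$$\|F\|=\max|F|,\qquad (E_UF)(x)=\mathbb E_{g\in G}\,F(g_Ux).$$
Each $E_U$ is a contraction.

For $u,t>0$, say that $G$ has *property* $\mathrm P(n,u,t)$ if for every $F:G^n\to\mathbb C$ there is a set $U$ with
$$|U|\ge u,\qquad\|E_UF\|\ge e^{-t}\|F\|.$$
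Let $\kappa(G)$ be the least $n\ge1$ for which $\mathrm P(n,n/2,n)$ holds. We allow $\kappa(G)=\infty$, although it will turn out to be finite.

**Lemma 3.1.** *Property $\mathrm P(n,u,t)$ implies $\kappa(G)\le2n\lceil t/u\rceil$.*

*Proof.* Put $b=\lceil t/u\rceil$ and let $F:G^{2nb}\to\mathbb C$. Suppose disjoint sets $U_1,\dots,U_j$ of total size less than $nb$ have been chosen. Put $F_j=E_{U_j}\cdots E_{U_1}F$, and let $|F_j|$ be maximal at $x$.

Choose disjoint sets $B_1,\dots,B_n$, each consisting of $b$ unused coordinates. Apply the property to
$$(g_1,\dots,g_n)\mapsto F_j\big((g_1)_{B_1}\cdots(g_n)_{B_n}x\big).$$
This gives a union $U_{j+1}$ of at least $u$ of the $B_i$ with
$$\|E_{U_{j+1}}F_j\|\ge e^{-t}\|F_j\|\ge e^{-|U_{j+1}|}\|F_j\|.$$

Stop when $U=U_1\cup\dots\cup U_j$ has size at least $nb$. Since $F_j=E_{U_j}\cdots E_{U_1}E_UF$, we have $\|E_UF\|\ge\|F_j\|\ge e^{-2nb}\|F\|$. ∎

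**Lemma 3.2.**

(a) $\beta(G)\le\kappa(G)$.

(b) *If $N\trianglelefteq G$, then $\kappa(G/N)\le\kappa(G)\le16\,\kappa(N)\kappa(G/N)$.*

(c) *If $A$ is abelian, then $\kappa(A)\ll m(A)(1+\log|A|)^2$.*

*Proof.* (a) Let $n=\kappa(G)$, let $v_1,\dots,v_n$ be linear forms, and let $\ell$ be a linear functional vanishing on the Hilbert ideal. The function $F(x)=\ell(\prod_i x_iv_i)$ satisfies $E_UF=0$ for all nonempty $U$. So $F=0$, and $v_1\cdots v_n$ lies in the Hilbert ideal.

(b) The first inequality follows by pulling back functions. For the second, put $a=\kappa(N)$ and $b=\kappa(G/N)$. Let $F:G^{ab}\to\mathbb C$, and split the coordinates into $b$ blocks of size $a$. Write $E^N_U$ for the average over $N$.

Apply the defining property of $\kappa(N)$ to each block in turn, on the $N^a$-orbit of a point where the current function has maximal modulus. We obtain a subset $U_j$ of the $j$th block, with $|U_j|\ge a/2$, such that
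$$F'=E^N_{U_b}\cdots E^N_{U_1}F\quad\text{satisfies}\quad\|F'\|\ge e^{-ab}\|F\|.$$

Let $|F'|$ be maximal at $x$. Then $F'((g_1)_{U_1}\cdots(g_b)_{U_b}x)$ is a function on $(G/N)^b$. Hence some union $U$ of at least $b/2$ of the $U_j$ has $\|E_UF'\|\ge e^{-b}\|F'\|$.

As $N$ is normal, $E_U$ commutes with every $E^N_{U_j}$, so $\|E_UF\|\ge\|E_UF'\|$. Thus $\mathrm P(ab,ab/4,2ab)$ holds, and Lemma 3.1 applies.

(c) Put $d=\lceil m(A)(1+\log|A|)\rceil$. Any $d$ characters of $A$ have a nonempty subfamily with trivial product [AGP, Theorem 1.1].

Let $n=2d$. A function $F$ on $A^n$ has a Fourier coefficient of modulus at least $|A|^{-n}\|F\|$, say at $(\chi_1,\dots,\chi_n)$. Repeatedly removing subfamilies with trivial product gives $U$ with $|U|\ge d$ and $\prod_{i\in U}\chi_i=1$. Then $E_U$ preserves this coefficient, so $\mathrm P(n,n/2,n(1+\log|A|))$ holds. Apply Lemma 3.1. ∎

## 4. Localizing the power sums

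**Proposition 4.1.** *Let $0<\delta\le1$ and $h_0\ge1$. Suppose that for every unit vector $w$ in every finite-dimensional unitary representation of $G$ there are subgroups $Y\trianglelefteq H\le G$ and a $Y$-fixed vector $y$, with $\|y\|\le1$, such that:*

- *$\kappa(H/Y)\le h_0$;*
- *the function $\phi(g)=\operatorname{Re}\langle gy,w\rangle$ is maximal at $g=1$, and $\phi(1)\ge\frac12$;*
- *$\phi(g)\le\phi(1)-\delta$ for all $g\notin H$.*

*Then $\kappa(G)\ll\delta^{-4}(1+\log|G|)^2h_0$.*

*Proof.* Put
$$\tau=\delta/32,\qquad u=\lceil h_0+\log|G|\rceil+1,\qquad n=\lceil2u/\tau^2\rceil .$$
Give $\mathbb CG$ the orthonormal basis $G$. Give $V=(\mathbb CG)^n$ the diagonal left action and the norm $\|v\|^2=\frac1n\sum_i\|v_i\|^2$.

Let $F:G^n\to\mathbb C$ be nonzero. Its multilinear extension $\widetilde F$ is a homogeneous polynomial of degree $n$ on $V$. Rescale $F$ so that $|\widetilde F|\le1$ on the unit sphere and $\widetilde F(w)=1$ for some unit vector $w$. Then $\|F\|\le1$, and
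$$|\widetilde F(w+v)|\le\|w+v\|^n\le\exp\big(n(\operatorname{Re}\langle v,w\rangle+\tfrac12\|v\|^2)\big).\tag{1}$$

*The contribution of $H$.* Take $H,Y,y$ for this $w$, and put $h=\kappa(H/Y)$. The function
$$(a_1,\dots,a_h)\mapsto\widetilde F\Big(w+\frac\tau h\sum_{j=1}^h(a_jy-y)\Big)$$
on $H^h$ factors through $(H/Y)^h$ and equals $1$ at the identity. So there are $a\in H^h$ and $J\subseteq[h]$, with $\sigma:=|J|/h\ge\frac12$, such that
$$\big|\mathbb E_{g\in H}\widetilde F(x+gz)\big|\ge e^{-h},\tag{2}$$
where
$$z=\frac\tau h\sum_{j\in J}a_jy,\qquad x=w-\tau y+\frac\tau h\sum_{j\notin J}a_jy .$$

*The remaining terms.* For $|\zeta|\le1$ and $g\in G$, the vector $v=x+\zeta gz-w$ has norm at most $2\tau$. Also $\operatorname{Re}\langle x-w,w\rangle\le-\tau\sigma\phi(1)$. Therefore:

- if $\zeta=1$ and $g\notin H$, then each $ga_j\notin H$, and $\operatorname{Re}\langle v,w\rangle\le-\tau\sigma\delta$;
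- if $|\zeta|=\frac14$ and $g$ is arbitrary, then $\operatorname{Re}\langle v,w\rangle\le-\tau\sigma/4$.

In both cases $\operatorname{Re}\langle v,w\rangle\le-4\tau^2$, so (1) gives
$$|\widetilde F(x+\zeta gz)|\le e^{-2n\tau^2}\le e^{-4u}.\tag{3}$$

*The power sums.* Consider the orbit mean
$$p(\zeta)=\mathbb E_{g\in G}\widetilde F(x+\zeta gz)=\sum_kp_k\zeta^k,$$
as in the mean value property of harmonic polynomials [St]. Here $k!\,p_k$ is the result of applying Noether's power sum $\mathbb E_g(\partial_{gz})^k$ to $\widetilde F$ at $x$.

By (2) and (3), $|p(1)|\ge e^{-h}/|G|-e^{-4u}\ge e^{1-u}-e^{-4u}$. By (3) and Cauchy's estimate, $|p_k|\le4^ke^{-4u}$. Hence
$$\Big|\sum_{k\ge u}p_k\Big|\ge e^{1-u}-4^ue^{-4u}\ge e^{-u}.$$

Let $v^U\in V$ have coordinates $z_i$ for $i\in U$ and $x_i$ otherwise. By multilinearity, $p_k=\sum_{|U|=k}\widetilde{E_UF}(v^U)$. We have $\|v^U\|\le\|x\|+\|z\|\le2$. The Cauchy–Schwarz and arithmetic–geometric mean inequalities give
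$$|\widetilde{E_UF}(v^U)|\le\|E_UF\|\,|G|^{n/2}\prod_i\|v^U_i\|\le\|E_UF\|\,|G|^{n/2}2^n .$$
There are at most $2^n$ sets $U$, so one with $|U|\ge u$ satisfies
$$\|E_UF\|\ge e^{-u}4^{-n}|G|^{-n/2}\ge e^{-n(3+\log|G|)}\|F\|.$$
Thus $\mathrm P(n,u,n(3+\log|G|))$ holds, and Lemma 3.1 finishes the proof. ∎

## 5. Descent to a smaller group

Call a group *monolithic* if it has a unique minimal normal subgroup and that subgroup is nonabelian. Let $\Lambda\ge2$ and $L=e^\Lambda$. Call $G$ *$\Lambda$-tame* if $\log|G|\le L$ and every monolithic section of $G$ is a quotient of a transitive permutation group of degree at most $L$. Sections of $\Lambda$-tame groups are $\Lambda$-tame.

We use the following known facts, in which $T$ is a nonabelian simple group.

- **(F1)** Every connected Cayley graph of a transitive group of degree $d$ has diameter at most $\exp(O(\log^4d\,\log\log d))$ [HS, Corollary 1.2].
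- **(F2)** If $T$ is a non-alternating section of $S_d$, then $\log|T|\ll\log^2d$. Indeed, $T$ is a composition factor of a primitive group of degree at most $d$. By [Ca], that group has order $d^{O(\log d)}$ or lies between $A_k^r$ and $S_k\wr S_r$ with $r\le\log_2d$.
- **(F3)** $|\mathrm{Aut}\,T|\le|T|^2$, $|\mathrm{Out}\,T|\ll\log|T|$, and $\log|T|\ll\log^2m(T)$. These follow from the list of simple groups [KL, Chapter 5]. For the last, use Landau's theorem for alternating groups, and $|T|\le q^{O(r^2)}$ and $m(T)\ge q^{cr}$ in Lie rank $r$ over $\mathbb F_q$.
- **(F4)** A solvable group of order at most $e^L$ has derived length $O(\Lambda)$ [Gl].
- **(F5)** For $k\ge400$, a subgroup of $A_k$ containing no $\mathrm{Alt}(X)$ with $|X|\ge0.95k$ has index at least $2^{k/20}$. This follows from [DM, Theorem 5.2A].

The goal of this section is the following result.

**Proposition 5.1.** *Let $G$ be $\Lambda$-tame, and let $1\ne N\trianglelefteq G$ be a direct product of nonabelian simple groups. Then $G$ has a section $G_1$ with*
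$$\log|G_1|\le\log|G|-c\Lambda^{-2}\log|N|,\qquad\log\kappa(G)\le\log\kappa(G_1)+O(\Lambda^5).$$

### 5.1 Short words

The next lemma uses iterated commutators in the manner of Babai and Seress [BS].

**Lemma 5.2.** *There is $\Delta=\exp(O(\Lambda^5))$ with the following property. Let $H$ be $\Lambda$-tame, and let $T$ be a nonabelian simple subnormal subgroup. Then every element of $T$ has word length at most $\Delta$ in any generating set of $H$.*

*Proof.* By (F1), all monolithic sections of $H$ have diameter at most $D=\exp(O(\Lambda^5))$. The normal closure $N$ of $T$ is a minimal normal subgroup of $H$. Put $C=C_H(N)$. Then $H/C$ is monolithic.

Suppose $a,b\notin C$ have length at most $l$, where $l\ge D$. The normal closure of $b$ in $H/C$ contains the socle, so it has trivial centralizer. Hence there is $x$ of length at most $D$ such that
$$[a,b^x]\notin C,\quad\text{and this element has length at most }8l.\tag{4}$$

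Let $K_1,\dots,K_s$ be the centralizers in $H$ of the nonabelian factors in a chief series of $H/N$. If there are none, take $K_1=H$. We have $s\le L$, and each $K_j$ contains $N$. With $M=\bigcap K_j$, the group $M/N$ is solvable, since $M$ cannot cover a nonabelian chief factor that it centralizes.

Each $H/K_j$ is monolithic or trivial. By Schreier's lemma, $K_j$ is generated by elements of length at most $2D+1$. One of them lies outside $C$, because $N\not\le C$.

Combine these $s$ elements by (4) along a balanced binary tree, of depth $O(\Lambda)$. This gives an element of $M\setminus C$. By (F4), another $O(\Lambda)$ applications of (4), with $a=b$, give a nontrivial element $a\in N$ of length at most $e^{O(\Lambda)}D$.

Every automorphism of $N$ induced by $H$ is induced by an element of length at most $D$. After one such conjugation, $a$ has a nontrivial component in $T$. Taking a commutator with a short element that acts as a suitable element of $T$ gives a nontrivial element of $T$. All its $T$-conjugates have length at most $e^{O(\Lambda)}D$. They generate $T$, whose diameter is at most $D$. ∎

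### 5.2 Admissible subgroups

Fix $G$ and $N=T_1\times\dots\times T_r$ as in Proposition 5.1. Call $T_i$ a *giant* if $T_i=A_k$ with $k\ge400$. Note that $r\le L$ and $k\le L$.

Define the *admissible* subgroups of $T_i$, and their weights $\psi$, as follows.

- The trivial subgroup is admissible, with weight $0$.
- If $T_i$ is not a giant, then $T_i$ is admissible, with weight $1$. We call it *large*.
- If $T_i=A_k$ is a giant, then $\mathrm{Alt}(X)$ is admissible when $|X|>0.9k$, with weight $(|X|-0.9k)^2/k$. We call it *large* when $|X|\ge0.95k$.

A subgroup $Y=\prod Y_i$ of $N$ is admissible if every $Y_i$ is, and then $\psi(Y)=\sum\psi(Y_i)$. Conjugation by $G$ preserves admissibility and weight.

The definitions, together with (F2) and (F5), give four properties.

- **(A1)** $\psi(Y)\le\log|Y|\le L$. Passing to a proper admissible subgroup lowers $\psi$ by at least $\gamma=1/(100L)$.
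- **(A2)** A large subgroup of $T_i$ has weight at least $\max(1,c\Lambda^{-2}\log|T_i|)$.
- **(A3)** If $K\le T_i$ contains no large subgroup, then $\log[T_i:K]\ge c\Lambda^{-2}\log|T_i|$.
- **(A4)** If $K\le T_i$ contains a large subgroup, then it contains a unique maximal one. This subgroup is simple and normal in $K$.

**Lemma 5.3.** *Let $N_J=\prod_{i\in J}T_i$ and $K\le N_J$. If no $K\cap T_i$ contains a large subgroup, then $\log[N_J:K]\gg\Lambda^{-2}\log|N_J|$.*

*Proof.* Let $\pi_i:K\to T_i$ be the projections. Suppose $\pi_i(K)$ has a maximal large subgroup $Z_i$. We claim that $\pi_i(\ker\pi_j)\not\supseteq Z_i$ for some $j\ne i$. Otherwise, since $Z_i$ is perfect, the iterated commutator of the groups $\ker\pi_j$, $j\neq i$, would be a subgroup of $K\cap T_i$ containing $Z_i$.

For this $j$, the group $\pi_i(\ker\pi_j)$ is normal in $\pi_i(K)$, so it meets the simple group $Z_i$ trivially. It therefore contains no large subgroup.

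For any ordering of $J$,
$$|K|=\prod_i|K_i|,\qquad K_i=\pi_i\Big(\bigcap_{j<i}\ker\pi_j\Big).$$
Consider one ordering and its reverse. For each $i$, in at least one of the two, $K_i$ contains no large subgroup. In one of the orderings, such indices account for at least half of $\log|N_J|$. Now apply (A3). ∎

In a unitary representation, let $P_Y$ be the orthogonal projection onto the $Y$-fixed vectors.

**Lemma 5.4.** *Let $X,X'$ be finite sets with $|X\cap X'|\ge2$. Put $a=|X\setminus X'|$ and $a'=|X'\setminus X|$. In every unitary representation of $\mathrm{Alt}(X\cup X')$,*
$$\|P_{\mathrm{Alt}(X)}P_{\mathrm{Alt}(X')}-P_{\mathrm{Alt}(X\cup X')}\|^2\le\frac a{|X|}\cdot\frac{a'}{|X'|}.$$

*Proof.* We use a standard coupling argument. It suffices to treat right translation on functions of $\pi\in\mathrm{Alt}(X\cup X')$. Write $P,P'$ for the first two projections. The range of $P$ consists of the functions of the $a'$-tuple $\pi|_{X'\setminus X}$. The range of $P'$ consists of the functions of the $a$-tuple $\pi|_{X\setminus X'}$.

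For a function $\varphi$ of injective tuples, put $\mathrm{Lip}\,\varphi=\max|\varphi(t)-\varphi(\rho t)|$, over tuples $t$ and transpositions $\rho$. This vanishes only for constant functions.

If $\varphi$ is a function of $a$-tuples, then $(P\varphi)(t)$ is its mean over the $a$-tuples $z$ disjoint from $t$. So
$$(P\varphi)(t)-(P\varphi)(\rho t)=\mathbb E_z\big(\varphi(z)-\varphi(\rho z)\big).$$
This is zero if $\rho$ preserves the set of entries of $t$. Otherwise $\rho$ moves exactly one point outside $t$, which occurs in $z$ with probability $a/|X|$. Thus $\mathrm{Lip}(P\varphi)\le(a/|X|)\,\mathrm{Lip}\,\varphi$.

The corresponding bound holds for $P'$. So every nonconstant eigenfunction of $PP'P$ has eigenvalue at most $aa'/(|X||X'|)$. ∎

The next lemma replaces supermodularity, which is unavailable because the projections do not commute.

**Lemma 5.5.** *For admissible $Y,Y'\le N$ there is a random admissible subgroup $W$ such that:*

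1. *$W\le Y\cap Y'$ with probability at least $\frac12$;*
2. *$2\,\mathbb E\psi(W)\ge\psi(Y)+\psi(Y')$;*
3. *$2\,\mathbb EP_W\ge P_Y+P_{Y'}$ in every unitary representation of $N$.*

*Proof.* Let $Y_i^+$ be the smallest admissible subgroup containing $Y_i$ and $Y_i'$, and let $Y_i^-$ be the largest one contained in both.

If $Y_i$ and $Y_i'$ are nested, put $\epsilon_i=\epsilon_i'=0$. Otherwise $Y_i=\mathrm{Alt}(X)$ and $Y_i'=\mathrm{Alt}(X')$ in a giant $A_k$. In the notation of Lemma 5.4, put $\epsilon_i=a/|X|$ and $\epsilon_i'=a'/|X'|$. Both are at most $1/9$.

Choose one number $\xi$ uniformly from $[0,1]$. Define $W^*=\prod W_i^*$ by
$$W_i^*=\begin{cases}Y_i&\text{if }\xi<\epsilon_i,\\ Y_i'&\text{if }\xi>1-\epsilon_i',\\ Y_i^+&\text{otherwise.}\end{cases}$$
Let $W$ equal $Y^-=\prod Y_i^-$ or $W^*$, each with probability $\frac12$. This gives (1).

We check (2) in each coordinate. Nested coordinates give equality. Otherwise put
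$$x=|X|-0.9k,\qquad x'=|X'|-0.9k,\qquad v=x+a'=x'+a\le k/10 .$$
After multiplying by $k$, the required inequality is
$$v^2+(x+x'-v)_+^2-x^2-x'^2\ \ge\ \epsilon_i(v^2-x^2)+\epsilon_i'(v^2-x'^2).$$
If $v\le x+x'$, the left side equals $2aa'$. If $v>x+x'$, it equals
$$aa'+v(x+x')-x^2-xx'-x'^2\ge aa'.$$
The right side is at most $2v(\epsilon_ia'+\epsilon_i'a)\le\frac49aa'$. This proves (2).

For (3), decompose the representation into joint eigenspaces of the commuting projections $P_{Y_i^\pm}$. All the operators involved preserve these spaces, so we may work on one of them.

If some $P_{Y_i^-}$ vanishes there, then $P_Y=P_{Y'}=0$. So assume $P_{Y^-}=1$, and put $I=\{i:P_{Y_i^+}=0\}$. If $I$ is empty, both sides of (3) equal $2$.

Otherwise let $\epsilon=\min_I\epsilon_i$ and $\epsilon'=\min_I\epsilon_i'$. The projections in coordinates outside $I$ act as the identity, so
$$2\,\mathbb EP_W\ge1+\epsilon P_Y+\epsilon'P_{Y'}.$$
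By Lemma 5.4, $\|P_YP_{Y'}\|\le\prod_{i\in I}\sqrt{\epsilon_i\epsilon_i'}\le\sqrt{\epsilon\epsilon'}$ on this space. For any vector $u$ in it, expanding $\|u-P_Yu-P_{Y'}u\|^2\ge0$ gives
$$\begin{aligned}\|P_Yu\|^2+\|P_{Y'}u\|^2&\le\|u\|^2+2\sqrt{\epsilon\epsilon'}\,\|P_Yu\|\|P_{Y'}u\|\\&\le\|u\|^2+\epsilon\|P_Yu\|^2+\epsilon'\|P_{Y'}u\|^2 .\end{aligned}$$
This proves (3). ∎

### 5.3 Proof of Proposition 5.1

We verify the hypothesis of Proposition 4.1. Let $w$ be a unit vector in a unitary representation of $G$. Put
$$f(Y)=\|P_Yw\|^2,\qquad\lambda=\frac1{2L^2},\qquad\theta=\frac\lambda{2L}.$$
Let $I$ be the set of indices $i$ for which some large $Z_i\le T_i$ satisfies $\|w-P_{Z_i}w\|^2\le\theta$.

**Case 1: $\sum_{i\in I}\log|T_i|\ge\frac12\log|N|$.** Put $Z=\prod_{i\in I}Z_i$. The projections $P_{Z_i}$ commute, so $f(Z)\ge1-r\theta\ge1-\lambda/2$.

Choose an admissible $Y$ maximizing $f(Y)+\lambda\psi(Y)^2$. Comparison with the trivial subgroup gives $f(Y)\ge\frac12$. Comparison with $Z$ gives
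$$\psi(Y)^2\ge\psi(Z)^2-\tfrac12\ge\tfrac12\psi(Z)^2 .$$
By (A1) and (A2), $\log|Y|\gg\Lambda^{-2}\log|N|$.

Take $H=N_G(Y)$ and $y=P_Yw$, so that $\phi(1)=f(Y)$. Let $g\in G$ and $Y'=gYg^{-1}$. Since $\psi(Y')=\psi(Y)$, maximality gives $f(Y')\le f(Y)$. The vector $gy$ is $Y'$-fixed, so
$$\phi(g)\le\sqrt{f(Y)f(Y')}\le\tfrac12\big(f(Y)+f(Y')\big)\le\phi(1).$$

Now let $g\notin H$, and take $W$ from Lemma 5.5. Then $\mathbb Ef(W)\ge\phi(g)$ and $\mathbb E\psi(W)\ge\psi(Y)$. With probability at least $\frac12$, the group $W$ is a proper subgroup of $Y$. By (A1),
$$\mathbb E\psi(W)^2\ge\psi(Y)^2+\mathbb E\big(\psi(W)-\psi(Y)\big)^2\ge\psi(Y)^2+\gamma^2/2 .$$
Maximality of $Y$ now gives $\phi(g)\le\phi(1)-\lambda\gamma^2/2$.

**Case 2: $\sum_{i\notin I}\log|T_i|>\frac12\log|N|$.** Take $Y=1$, $y=w$, and
$$H=\big\langle g\in G:\ \|gw-w\|\le\sqrt\theta/\Delta\big\rangle .$$
Then $\phi(g)=1-\frac12\|gw-w\|^2$. So $\phi$ is maximal at $1$, and $\phi(g)\le1-\theta/(2\Delta^2)$ outside $H$.

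Suppose $H\cap T_i$ contains a large subgroup. By (A4), its maximal large subgroup $Z_i$ is simple and subnormal in $H$. By Lemma 5.2, every element of $Z_i$ moves $w$ by at most $\sqrt\theta$. Averaging over $Z_i$ shows that $i\in I$.

So Lemma 5.3 applies to $H\cap N_J$, where $J$ is the complement of $I$. It gives
$$\log[G:H]\ge\log[N_J:H\cap N_J]\gg\Lambda^{-2}\log|N|.$$

In both cases $\log|H/Y|\le\log|G|-c\Lambda^{-2}\log|N|$, and the gap is at least $\delta=\exp(-O(\Lambda^5))$. Among the sections satisfying this order bound, let $G_1$ maximize $\kappa$. Apply Proposition 4.1 with $h_0=\kappa(G_1)$. ∎

## 6. Proof of Theorem B

**Corollary 6.1.** *Let $G$ be $\Lambda$-tame, let $B\trianglelefteq G$, and let $R$ be the solvable radical of $B$. Then $G$ has a section $G_1$ with*
$$\log|G_1|\le\log|G|-c\Lambda^{-3}\log|B|,$$
$$\log\kappa(G)\le\log\kappa(G_1)+O\big(\Lambda\log m(R)+\Lambda^5\big).$$

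*Proof.* By (F4) and Lemma 3.2, $\log\kappa(R)\ll\Lambda(\log m(R)+\Lambda)$ and $\kappa(G)\le16\kappa(R)\kappa(G/R)$. If $B=R$, take $G_1=G/R$.

Otherwise the socle $N$ of $B/R$ is a product of $r\le L$ nonabelian simple groups, and it is normal in $G/R$. The group $B/R$ embeds in $\mathrm{Aut}\,N$, so (F3) gives
$$\log|B/R|\le\log(|N|^2r!)\ll\Lambda\log|N|.$$
Apply Proposition 5.1 to $G/R$. ∎

**Theorem 6.2.** *If $G$ is $\Lambda$-tame, then $\log\kappa(G)\ll\Lambda^5\log m(G)+\Lambda^9$.*

*Proof.* Apply Corollary 6.1 repeatedly, with $B$ the whole current group. Each step multiplies the logarithm of the order by at most $1-c\Lambda^{-3}$, and does not increase $m$. After $O(\Lambda^4)$ steps the group is trivial. ∎

*Proof of Theorem B.* The lower bound is Schmid's. Let $G\ne1$ and $\alpha=\alpha(G)$, so that $\alpha\ge m(G)\ge2$.

An abelian subgroup $A\cong\prod C_{n_i}$ satisfies $\beta(A)\ge1+\sum(n_i-1)\ge\log_2|A|$ [Sc]. Hence $|A|\le2^\alpha$. A maximal abelian normal subgroup $A$ of a Sylow subgroup $P$ is self-centralizing in $P$, so
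$$|P|\le|A|\,|\mathrm{Aut}\,A|\le2^{\alpha+\alpha^2}.$$
All prime divisors of $|G|$ are at most $\alpha$. Therefore $\log|G|\ll\alpha^3$.

A monolithic section with socle $T^r$ acts faithfully and transitively on the conjugates of a nontrivial element of one factor $T$. The degree of this action is at most $r|T|$. Here $r\le\log|G|$, and $\log|T|\ll\log^2\alpha$ by (F3).

So $G$ is $\Lambda$-tame with $\Lambda\ll\log^2\alpha$. Theorem 6.2 and Lemma 3.2(a) give $\log\beta(G)\ll(\log\alpha)^{18}$. ∎

## 7. Proof of Theorem A

Let $n$ be large. The notation $\widetilde O(\cdot)$ suppresses a fixed power of $\log n$.

The group $S_n$ is $(2\log n)$-tame. To see this, let $G\le S_n$ have a monolithic quotient $G/K$, and let $K_1,\dots,K_s$ be the kernels of $G$ on its orbits. If every $K_j$ had nontrivial image in $G/K$, every image would contain the perfect socle. So would the image of their iterated commutator, which is trivial. Hence some $K_j\le K$, as required.

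By Theorem 6.2, every section $G$ of $S_n$ therefore satisfies
$$\log\kappa(G)=\widetilde O\big(1+\log m(G)\big).\tag{5}$$
To remove the logarithmic factors, we postpone the abelian sections of large exponent until the end.

**Lemma 7.1.** *Let $G\le S_n$ and $n^{1/9}\le Q\le n$. There are normal subgroups $B\le M$ of $G$ such that:*

1. *every abelian composition factor of $B$ has order at most $Q$;*
2. *$G/M$ embeds in a symmetric group of degree at most $n/Q$;*
3. *$M/B$ embeds in a product of at most $n/Q$ groups $\mathrm{AGL}_a(p)$, and the distinct degrees $p^a$ that occur have sum at most $n$.*

*In particular, $\log|G/B|=\widetilde O(n/Q)$.*

*Proof.* On each orbit of size greater than $Q$, choose a maximal chain of block systems, beginning with the singletons. Call the blocks of the first system with block size greater than $Q$ *upper blocks*, and those of the preceding system *lower blocks*. The stabilizer of an upper block induces a primitive group on the lower blocks inside it. Call the orbit *affine* if this primitive group has abelian socle.

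Let $M$ be the kernel of the action on all upper blocks. Let $B$ be the kernel of $M$ on the lower blocks in affine orbits. There are at most $n/Q$ upper blocks, and each affine orbit contributes a single degree $p^a$, at most its size. This gives (2) and (3).

Let $B_0\le B$ be the kernel on all lower blocks. Its orbits have size at most $Q$, so all prime divisors of its order are at most $Q$. The group $B/B_0$ is a subdirect product of normal subgroups of non-affine primitive groups of degree at most $n$. Its composition factors are therefore composition factors of those primitive groups.

By the O'Nan–Scott theorem, each such group lies between $T^r$ and $\mathrm{Aut}(T)\wr S_r$, with $T$ nonabelian simple and $r\ll\log n$. We have $|\mathrm{Out}\,T|\le4$ if $T$ is alternating, and $|\mathrm{Out}\,T|\ll\log^2n$ otherwise, by (F2) and (F3). So its abelian composition factors have order $O(\log^2n)\le Q$. ∎

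**Lemma 7.2.** *If $\mathcal P$ is a set of primes with sum at most $n$, then*
$$\log\operatorname{lcm}\{p-1:p\in\mathcal P\}\ll\sqrt{n\log\log n}.$$

*Proof.* Put $x=\sqrt n\,\log n/\sqrt{\log\log n}$. At most $n/x$ members of $\mathcal P$ exceed $x$. They contribute at most $(n/x)\log n=\sqrt{n\log\log n}$.

For the remaining members, each prime $q$ dividing some $p-1$ contributes at most $\log x$. There are $O(x/\log^2x)$ primes $q\le x/\log x$.

If $q>x/\log x$, then $p=aq+1$ with $a\le\log x$. The standard upper bound sieve [HR, Chapter 2] gives, uniformly for these $a$,
$$\#\{q\le x/a:\ q\text{ and }aq+1\text{ are prime}\}\ll\frac{x}{\varphi(a)\log^2x},$$
where $\varphi$ is Euler's function. Since $\sum_{a\le\log x}1/\varphi(a)\ll\log\log x$, the total contribution is $O(x\log\log x/\log x)=O(\sqrt{n\log\log n})$. ∎

*Proof of Theorem A.* Given a section $G$ of $S_n$, write it as a quotient of a subgroup $\widehat G\le S_n$. For a given $Q$, take $\widehat B\le\widehat M\le\widehat G$ from Lemma 7.1, and let $B$ be the image of $\widehat B$ in $G$.

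The solvable radical $R$ of $B$ involves only primes at most $Q$. Every prime power dividing the order of an element of $R$ is at most $n$. Hence $\log m(R)\le Q\log n$.

By Corollary 6.1, whenever $\log|B|>Z$ we can pass to a section whose logarithmic order is smaller by at least $cZ/\log^3n$. The cost in $\log\kappa$ is $\widetilde O(Q)$.

Starting with $G=S_n$, we repeat this step in two stages, choosing $B$ afresh each time.

*Stage 1.* Take $Q=n^{2/9}$ and $Z=n^{7/9}$, and continue until $\log|B|\le Z$. There are $\widetilde O(n^{2/9})$ steps, of total cost $\widetilde O(n^{4/9})$. By Lemma 7.1, the resulting group has $\log|G|=\widetilde O(n^{7/9})$.

*Stage 2.* Take $Q=n^{1/9}$ and $Z=n^{4/9}$, and again continue until $\log|B|\le Z$. There are $\widetilde O(n^{3/9})$ steps, of total cost $\widetilde O(n^{4/9})$.

For the final group $G$, (5) gives $\log\kappa(B)=\widetilde O(n^{4/9})$. The group $G/B$ is a quotient of $\widehat G/\widehat B$. Also $\widehat G/\widehat M$ is a permutation group of degree at most $n^{8/9}$. So Landau's theorem and (5) give $\log\kappa(\widehat G/\widehat M)=\widetilde O(n^{4/9})$. By Lemma 3.2(b),
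$$\log\kappa(S_n)\le\log\kappa(\widehat M/\widehat B)+\widetilde O(n^{4/9}).\tag{6}$$

The embedding in Lemma 7.1(3) gives a normal series of $\widehat M/\widehat B$ with three factors.

- The first is its intersection with the group of translations. This is an abelian section of $S_n$. By Lemma 3.2(c), it has $\log\kappa\le\log m(S_n)+O(\log n)$.
- The quotient embeds in a product of groups $\mathrm{GL}_a(p)$. The second factor is its intersection with the product of those having $a=1$. It is abelian, of exponent dividing $\operatorname{lcm}(p-1)$ over these primes $p$. By Lemmas 3.2(c) and 7.2, it has $\log\kappa\ll\sqrt{n\log\log n}$.
- The third factor embeds in the product of those having $a\ge2$. There are $O(n^{1/3})$ proper prime powers up to $n^{2/3}$, and at most $n^{1/3}$ distinct larger degrees occur. So this factor has $\log m=\widetilde O(n^{1/3})$. By (5), it has $\log\kappa=\widetilde O(n^{1/3})$.

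Combining these estimates with (6) and Lemma 3.2 gives
$$\log\beta(S_n)\le\log\kappa(S_n)\le\log m(S_n)+O\big(\sqrt{n\log\log n}\big).$$
Finally, Schmid's inequality gives $m(S_n)\le\beta(S_n)$ and $\frac12m(S_n)\le m(A_n)\le\beta(A_n)\le\beta(S_n)$. ∎
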